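\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\parag}[1]{\vspace{2mm}

\noindent{\bf #1} }

\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\pts}{\mathcal P}
\newcommand{\ball}{\mathcal B}
\newcommand{\bp}{{\boldsymbol\pi}}
\def\eps{\varepsilon}

\title{Linearly Many Distinct Distances with $\ell_p$ Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of growth in Erd\H os's distinct distances problem under the $\ell_p$ metric, for every even $p\ge4$. Every set of $n$ points in the plane spans $\Omega_p(n)$ distinct distances, and this is tight. The previous best bound was $\Omega(n^{6/7-\eps})$.
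\end{abstract}

\section{Introduction}

The distinct distances problem goes back to a 1946 paper of Erd\H os \cite{Erdos46}. Writing $D(\pts)$ for the set of distances between distinct points of $\pts\subset\RR^2$, it asks how small $|D(\pts)|$ can be when $|\pts|=n$. Under the Euclidean metric, a square section of the integer lattice spans $O(n/\sqrt{\log n})$ distances, and Guth and Katz \cite{GK} proved the lower bound $\Omega(n/\log n)$.

Under any norm, $n$ evenly spaced points on a line span $n-1$ distances. One would like to know which norms allow an asymptotically better construction, as the Euclidean norm does. Alon, Buci\'c, and Sauermann \cite{ABS}, building on Matou\v sek \cite{Mat}, showed that the minimum is $(1-o(1))n$ for most norms in the sense of Baire category. Their argument does not identify any such norm.

\parag{A tight bound for $\ell_p$ metrics.}
Garibaldi \cite{Gar} proved the bound $\Omega(n^{4/5})$ for every $\ell_p$ metric with $1<p<\infty$. Matthews \cite{PM} raised it to $\Omega(n^{6/7-\eps})$ for integer $p$. Recently, MacArthur and Sheffer \cite{MS} obtained $\Omega(n^{5/6})$ for all real $p>1$, and extended the exponent $6/7-\eps$ to a class of semi-algebraic norms. Their list of open problems asks for a strictly convex norm whose minimum is $\Theta(n)$, and for the answer under any one $\ell_p$ metric with $1<p<\infty$. The following theorem gives both, the second up to a constant factor.

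\begin{theorem}\label{th:main}
Let $p\ge4$ be even. Under the $\ell_p$ metric, every set $\pts$ of $n$ points in $\RR^2$ satisfies
\[ |D(\pts)|=\Omega_p(n). \]
Thus, the minimum number of distinct distances is $\Theta_p(n)$.
\end{theorem}

It is an immediate consequence of the following robust version.

\begin{theorem}\label{th:robust}
For every even $p\ge4$ there exists $c>0$ with the following property. Let $\pts$ be a set of $n\ge2$ points in $\RR^2$, and let $D$ be a set of at most $cn$ positive numbers. Then at least $cn^2$ ordered pairs of distinct points of $\pts$ span an $\ell_p$ distance that is not in $D$.
\end{theorem}

Both statements are false for $p=2$. Our proof gives no explicit value of $c$. It does not cover odd $p$, or distances from a single point.

\parag{The approach.}
The form $x^p+y^p$ is a product of $p$ linear forms. We move a counterexample into a number field and group its points into cells, according to the residue of one linear form modulo a prime. All distances within a cell are divisible by that prime, so a typical cell is a smaller counterexample. We show that this descent can always be continued, and that it cannot continue for long.

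Two facts separate $p\ge4$ from $p=2$. First, distances determine a typical configuration up to a translation and finitely many choices, with no freedom to rotate. Since many cells share a small set of distances, a counterexample must have a small difference set. Second, any three of the linear forms are linearly dependent. Through a determinant estimate, this forces every round of the descent to produce new primes of substantial weight. The small difference set lets us transfer these primes back to the original set, where the product formula bounds their total weight.

Partitions at all places of a number field, with random grids at the infinite places, come from OpenAI's proof \cite{OAI} that some point determines $n^{1-\eps}$ Euclidean distances. Our identity \eqref{eq:id} is a form of the overlap identity there, and that proof also compares a configuration with its small cells. The use of a few large prime factors follows the work of Erd\H os and Mahler \cite{EM} on values of binary forms. Our determinants are in the spirit of Bombieri and Pila \cite{BP}. Lemma \ref{le:det} is a finite analogue of Yuan's equidistribution theorem \cite{Yuan}, and is proved with displacement rank, as in \cite{BT}.

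Section \ref{sec:alg} contains the geometric tools and Section \ref{sec:heights} the arithmetic ones. Section \ref{sec:descent} sets up the descent. Theorem \ref{th:robust} is proved in Section \ref{sec:proof}.

\section{Sets with few distances}\label{sec:alg}

Fix an even $p\ge4$. For $u=(u^{(1)},u^{(2)})$, write
\[ F(u)=(u^{(1)})^p+(u^{(2)})^p=\prod_{i=1}^pL_i(u),\qquad L_i(u)=u^{(1)}-\zeta_iu^{(2)},\qquad \zeta_i^p=-1. \]
No $\zeta_i$ is real, so every $L_i$ is injective on $\RR^2$.

\parag{Bad sets.}
If Theorem \ref{th:robust} fails, then there is a sequence of sets $\pts\subset\RR^2$ and $D\subset\RR_{>0}$ such that
\[ n=|\pts|\to\infty,\qquad |D|=o(n),\qquad F(x-x')\in D\text{ for all but $o(n^2)$ pairs }x,x'\in\pts. \]
We then say that $\pts$ is \emph{bad}, and call the pairs with $F(x-x')\in D$ \emph{edges}. Asymptotic notation refers to the sequence, and we pass to subsequences freely. ``Almost all'' means all but an $o(1)$ fraction. A subset of $\Omega(n)$ points of a bad set is bad. We assume that every element of $D$ is the value of an edge. By the transfer principle for real closed fields, we also assume that all coordinates are algebraic.

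We use the following standard results.
\begin{itemize}[noitemsep,topsep=2pt,leftmargin=5mm]
\item (Pach--Sharir \cite{PS}.) Consider $N$ points and $N$ algebraic curves of bounded degree in $\RR^2$. If any two curves share $O(1)$ points and any two points lie on $O(1)$ curves, then there are $O(N^{4/3})$ incidences.
\item (Balog--Szemer\'edi--Gowers \cite[Theorem 2.29]{TV}.) If $|U|\le Yn$ and $\Omega(n^2)$ pairs from $\pts$ have their difference in $U$, then there are $A_1,A_2\subset\pts$ of size $\Omega(n)$ with $|A_1-A_2|=O(Y^3n)$.
\item (Pl\"unnecke--Ruzsa \cite{TV}.) If $|A-A|\le Y|A|$, then $|A+A-A|\le Y^3|A|$.
\end{itemize}

\begin{lemma}\label{le:bounded}
A curve of bounded degree contains $o(n)$ points of a bad set.
\end{lemma}
\begin{proof}
We may assume that the curve is irreducible. If $a$ is on the curve and $t>0$, then $F(x-a)=t$ has $O(1)$ solutions on the curve, by B\'ezout's theorem. Thus, the curve spans $O(n|D|)=o(n^2)$ edges.
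\end{proof}

It follows that almost all tuples of points of $\pts$ avoid the zero set of any given nonzero polynomial of bounded degree.

\parag{Rigid tuples.}
A tuple $(x_1,x_2,x_3,a_1,\dots,a_4)$ is \emph{rigid} if translations are the only infinitesimal motions that preserve the twelve values $F(a_i-x_j)$. Modulo translations, a rigid tuple is an isolated solution of twelve equations of degree $p$. Hence, any twelve values are attained by $O(1)$ translation classes of rigid tuples.

\begin{lemma}\label{le:rigid}
Let $\pts$ be bad, and let $x_1,x_2,x_3$ have distinct first coordinates or distinct second coordinates. Then almost all $(a_1,\dots,a_4)\in\pts^4$ complete them to a rigid tuple.
\end{lemma}
\begin{proof}
Assume that the first coordinates are distinct. For a point $a$, set $X_j=(a^{(1)}-x_j^{(1)})^{p-1}$ and $Y_j=(a^{(2)}-x_j^{(2)})^{p-1}$. Velocities $(\xi_j,\eta_j)$ of the points $x_j$ extend to $a$ only if
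\[ \det\big(X_j,\ Y_j,\ \xi_jX_j+\eta_jY_j\big)_{j=1,2,3}=0. \]
Suppose that this holds for all $a$. The coefficient of $(a^{(2)})^{2p-2}$ is the cyclic sum of $X_1(\eta_3-\eta_2)$. The $X_j$ are linearly independent, so the $\eta_j$ are equal. Setting $a^{(1)}=x_1^{(1)}$ now gives $\xi_2=\xi_3$, and by symmetry the $\xi_j$ are equal.

Thus, while the space of admissible velocities has dimension more than two, every new point $a$ outside a curve of bounded degree lowers this dimension. Four points suffice. Outside the curve $X_1Y_2=X_2Y_1$, the velocity of $a$ is determined by those of the $x_j$. Lemma \ref{le:bounded} completes the proof.
\end{proof}

\parag{Curves of high degree.}
Set $\gamma=1/500$. We say that $\pts$ is \emph{spread} if every curve of degree at most $n^\gamma$ contains $O(n^{1-3\gamma})$ of its points. The last step of the following proof is as in Elekes, Nathanson, and Ruzsa \cite{ENR}.

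\begin{lemma}\label{le:spread}
A bad set becomes spread after removing $o(n)$ points.
\end{lemma}
\begin{proof}
Repeatedly remove the points of a curve of degree at most $n^\gamma$ that contains more than $n^{1-3\gamma}$ points. The removed points lie on a curve of degree at most $n^{4\gamma}$. It therefore suffices to rule out a bad set that lies on a curve of degree $k\le n^{1/100}$.

Cut this curve into $O(k^3)$ points and arcs, each arc lying in one irreducible component and being a graph over one of the axes. There are $(1-o(1))n$ triples $(x_1,x_2,x_3)$ of consecutive points on an arc. Fix $a\in\pts$. On each component, $F(a-\cdot)$ is either constant or attains each value at most $p$ times the degree of the component. So for all but $O(|D|)$ triples, this function maps the subarc of the triple to an interval with at most $k$ elements of $D$.

Add arbitrary points $a_1,\dots,a_4\in\pts$ to these triples. Almost all of the $(1-o(1))n^5$ resulting tuples are rigid and have one of $O((|D|k^2)^4)$ lists of values. Grouping them by translation class and by the components that contain $a_1$ and $a_2$ gives $o(n^4k^{10})$ groups. Thus, almost every pair $(a_1,a_2)$ has at least $n/k^{10}$ translates in $\pts^2$ on the same two components. By B\'ezout's theorem, the second component is the translate of the first by $a_2-a_1$. An irreducible curve other than a line has no translation symmetry, so such components account for at most $k^2n$ pairs. We conclude that almost all of $\pts$ lies on at most $k$ lines that are parallel to one vector $e$.

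Let $U$ be the set of vectors $u$ with $F(u)\in D$ that are the difference of at least $n/k^{10}$ pairs from some two of these lines. Almost all pairs have their difference in $U$, so $|U|\ge(1-o(1))n$. Also, $U$ lies on at most $k^2$ lines. For two of them, consider the curve $F(u_0+se)=F(u_0'+s'e)$ in the $(s,s')$-plane, where $s$ and $s'$ are coordinates in the direction $e$. Let $A$ be the set of such coordinates of the points of $\pts$. If a non-line component contains $j$ pairs from $U^2$, then its translates by $A^2$ have at least $j(n/k^{10})^2$ incidences with $A^2$. Hence $j=O(k^{20}n^{2/3})$, and in total there are $O(k^{24}n^{2/3})=o(n)$ such pairs. On a line component, the homogeneity of $F$ shows that the two vectors differ by one of the eight linear isometries of the $\ell_p$ plane. This gives $|U|\le8|D|+o(n)$, a contradiction.
\end{proof}

\section{Heights and partitions}\label{sec:heights}

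The implied constants in the conclusions of this section depend only on $p$.

\parag{Heights.}
Let $\KK$ be a number field that contains the $\zeta_i$ and all the coordinates. Its degree is not assumed to be bounded. For a place $v$, let $|\cdot|_v$ extend the usual absolute value or the $\ell$-adic one. The letter $\ell$ always denotes the prime below a finite place $v$. We write $\int dv$ for the sum over places with weights $[\KK_v:\mathbb Q_v]/[\KK:\mathbb Q]$. The places above a given prime have total weight one, and so do the infinite places, which are all complex. The \emph{product formula} states that $\int\log|z|_v\,dv=0$ for $z\ne0$.

For a vector $u$, let $|u|_v$ be the largest absolute value of a coordinate. The height of $u$ is $h(u)=\int\log^+|u|_v\,dv$, and the height of its direction is $h[u]=\int\log|u|_v\,dv$. A bad set is \emph{normalized}, with parameter $H\ge1$, if every point has height $O(H)$ and almost all pairs satisfy $1+h[x-x']=\Omega(H)$.

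\begin{lemma}\label{le:normal}
A bad set becomes normalized after translating, scaling, and removing $o(n)$ points.
\end{lemma}
\begin{proof}
Suppose that a positive fraction of the pairs satisfy $1+h[x-x']\le H'$. We claim that, after a translation and a scaling, almost all points have height $O(H')$. The lemma then follows by taking $H$ to be the median of $1+h[x-x']$. Indeed, the claim also shows that almost all pairs have $1+h[x-x']=O(H')$, so it cannot apply with $H'$ a small multiple of $H$.

Let $x_1,x_2,x_3$ be non-collinear, and let $\beta_j(a)$ be the barycentric coordinates of a point $a$. If the lines through points $x_j'$ with directions $a-x_j$ are concurrent, then
\[ \sum_j\beta_j(a)\det(x_j',a-x_j)=0. \]
This is a linear equation in the $x_j'$. Up to a common factor, its coefficients are polynomials in the three directions. For $a$ on the line $x_1x_2$, the left side is $\beta_1\beta_2\det(x_1'-x_2',x_2-x_1)$. So the equation holds for all $a$ only when the two triangles have parallel sides. As in Lemma \ref{le:rigid}, for almost all tuples $(x_1,x_2,x_3,a_1,a_2,a_3)$ the nine directions determine the triangle $x_1x_2x_3$ up to translation and scaling, through a linear system (compare \cite{BR}).

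For a positive fraction of these tuples, all nine directions have height at most $H'$. Fix $x_1,x_2$ that appear with $\Omega(n)$ choices of $x_3$. Move $x_1$ to the origin and scale a coordinate of $x_2$ to $1$. By Cramer's rule, these $\Omega(n)$ points have height $O(H')$. Since $|D|=o(n)$, for almost every $a\in\pts$ some curve $F(x-a)=t>0$ contains $p^2+1$ of them. This curve is irreducible, so those points determine it. Thus its coefficients, and with them $a$, have height $O(H')$.
\end{proof}

From now on, all bad sets are normalized.

\parag{Partitions.}
A place $v$, an index $i$, and $s\in\RR$ define a \emph{partition} $\pi=(v,i,s)$ of $\pts$ into \emph{cells}. For finite $v$, the cells are cut out by the cosets of the group
\[ \Lambda_\pi=\{u\in\KK^2:\ |L_i(u)|_v\le e^{-s}\}. \]
Every element of $\KK^2/\Lambda_\pi$ has order a power of $\ell$. For infinite $v$, the cells are the preimages under $L_i$ of the half-open squares of a grid with diagonal $e^{-s}$. The grid is shifted and rotated uniformly at random, and these choices are part of $\pi$. The measure $d\pi$ combines $dv$, summation over $i$, $ds$, and this randomness. We say that $\pi$ \emph{joins} two points if they are in the same cell. The partitions with $s>0$ that join two given distinct points have measure $O(H)$.

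A \emph{threshold} is a finitely supported function $\tau_v\ge0$ that is at least $2$ at the infinite places. Set $\|\tau\|=\int\tau_v\,dv$. A partition is \emph{deep} if $s>\tau_v$, and \emph{shallow} otherwise. For $x\neq x'$, let $K_\tau(x,x')$ be the measure of the deep partitions that join $x$ and $x'$. Set $K_\tau(x,x)=0$, and extend $K_\tau$ bilinearly to measures.

Let $\mu_C$ be the uniform probability measure on $C\subset\pts$. When working in $C$, we restrict partitions to $C$ and call $\mu_C(B)$ the \emph{density} of a cell $B$. Each triple $(\pi,x,x')$ in which $\pi$ joins distinct $x,x'\in C$ receives the \emph{mass} $d\pi/|C|^2$. This defines the mass of any family of joined pairs, cells, or partitions. The total deep mass is $w_\tau(C)=K_\tau(\mu_C,\mu_C)$.

Fix $x\ne x'$, $v$, and $i$. The measure of the shallow partitions that separate the pair, minus that of the deep ones that join it, is $\tau_v+\log|L_i(x-x')|_v$, plus an absolute positive constant if $v$ is infinite. By the product formula, the shallow partitions that separate the pair have total measure $K_\tau(x,x')+N_\tau$, where $N_\tau=p\|\tau\|+O(1)$ does not depend on the pair. Hence, every signed measure $\alpha$ on $\pts$ with total sum zero satisfies
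\begin{equation}\label{eq:id}
\int_{\rm shallow}\ \sum_{B}\alpha(B)^2\,d\pi=N_\tau\|\alpha\|_2^2-K_\tau(\alpha,\alpha),
\end{equation}
where $B$ runs over the cells of $\pi$.

For $s>0$, set $D_\pi=\{t\in D:|t|_v\le e^{-s/2}\}$. Each $t$ belongs to $D_\pi$ for a set of partitions of measure $O(H)$. Let $\kappa_\tau(t)$ be the measure of the deep $\pi$ with $t\in D_\pi$. If $F(x-x')\in D_\pi$, then $|L_j(x-x')|_v\le e^{-s/(2p)}$ for some $j$. When $s>4p\tau_v$, the partition $(v,j,s/(4p))$ then joins the pair with probability at least $1/2$. Therefore
\begin{equation}\label{eq:kappa}
\kappa_{4p\tau}(F(x-x'))=O(K_\tau(x,x')).
\end{equation}
Call $x$ \emph{exceptional} for $\pi$ if $0<s\le2p\log(c_v\max\{1,|x|_v\})$, where $c_v=4$ for infinite $v$ and $c_v=1$ otherwise. Each point is exceptional for a set of partitions of measure $O(H)$. If $\pi$ has $s>0$ and joins an edge with no exceptional endpoint, then the value of this edge is in $D_\pi$.

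\parag{Two determinants.}
In the rest of this section, $\pts$ is bad and spread. For a threshold $\tau$, set
\[ W_\tau=w_\tau(\pts)+(\|\tau\|+\log n)\,n^{-\gamma}. \]
For any three of the $L_i$, fix nonzero multiples $Z_1,Z_2,Z_3$ with $Z_1+Z_2+Z_3=0$. The next lemma says that, when $W_\tau$ is small, $Z_3$ is distributed as if $Z_1$ and $Z_2$ were independent.

\begin{lemma}\label{le:det}
Let $\delta\ge n^{-\gamma/4}$. There are numbers $\lambda_v\ge0$ with $\int\lambda_v\,dv=O(\delta^{-2}W_\tau)$ such that, for all choices and orderings of $Z_1,Z_2,Z_3$ and every closed ball $\ball\subset\KK_v$,
\[ \Pr[Z_3(x)\in\ball]\le\Pr[-Z_1(a)-Z_2(b)\in e^{\lambda_v}\ball]+\delta. \]
Here $x,a,b$ are independent uniform points of $\pts$, and $e^\lambda\ball$ is the concentric ball with $e^\lambda$ times the radius.
\end{lemma}
\begin{proof}
It suffices to treat one choice of the forms. Set $k=\lfloor n^\gamma/2\rfloor$, and choose independent uniform points $a_1,\dots,a_k,b_1,\dots,b_k,x_1,\dots,x_{k^2}$. Consider the $k^2\times k^2$ matrix
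\[ E_{r,ij}=\frac1{Z_1(x_r-a_i)\,Z_2(x_r-b_j)}. \]
When the $a_i$ and $b_j$ are distinct, a nonzero combination of the columns vanishes only on a curve of degree at most $2k$. Since $\pts$ is spread, with probability $1-o(1)$ all the points are distinct and $\det E\ne0$. We condition on this event.

Let $\varrho_{r,v}$ be the largest absolute value in row $r$, multiplied by $4k$ when $v$ is infinite. By Hadamard's inequality, $g_v=\sum_r\log\varrho_{r,v}-\log|\det E|_v$ is nonnegative. The amount by which $-\log|Z_1(x_r-a_i)|_v$ exceeds $\tau_v$ is $O(1)$ times the contribution of $v$ to $K_\tau(x_r,a_i)$, up to a term that is independent of the points and has bounded integral. The same holds for $Z_2$. Thus $\EE\int\log\varrho_{r,v}\,dv=O(\|\tau\|+kw_\tau(\pts)+\log k)$, and the product formula gives
\[ \EE\int g_v\,dv=O(k^3W_\tau). \]

Suppose that a ball $\ball$ with center $z$ violates the inequality for some $\lambda>0$. Set $\xi_r=Z_3(x_r)-z$ and $\theta_{ij}=-Z_1(a_i)-Z_2(b_j)-z$. Call a row \emph{inner} if $z+\xi_r\in\ball$, and a column \emph{inner} if $z+\theta_{ij}\in e^\lambda\ball$. By Chebyshev's inequality, with probability $1-o(1)$ the inner rows outnumber the inner columns by at least $\delta k^2/2$. We have
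\[ (\theta_{ij}-\xi_r)E_{r,ij}=\frac1{Z_1(x_r-a_i)}+\frac1{Z_2(x_r-b_j)}, \]
and this matrix has rank at most $2k$. Set $d=\lfloor\delta k/8\rfloor$. On the columns that are not inner, the matrix
\[ E_{r,ij}\big(1-(\xi_r/\theta_{ij})^d\big)=(\theta_{ij}-\xi_r)E_{r,ij}\sum_{l<d}\xi_r^l\theta_{ij}^{-l-1} \]
therefore has rank at most $2dk$. So the inner rows of $E$ are a sum of two matrices. The first has rank at most the number of inner rows minus $\delta k^2/4$. The second has entries at most $e^{-d\lambda}$ times the corresponding entries of $E$. When we expand $\det E$ multilinearly, every nonzero term uses at least $\delta k^2/4$ rows of the second matrix. The factor $4k$ absorbs the number of terms at an infinite place. Hence $g_v\ge d\lambda\delta k^2/4$, and $\lambda=O(\delta^{-2}k^{-3}\EE g_v)$. We take $\lambda_v$ to be a large multiple of $\delta^{-2}k^{-3}\EE g_v$.
\end{proof}

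For a large $q\le\sqrt n$, let $r_v$ be the least radius of a ball that contains a fraction $1/q$ of some $L_i(\pts)$. Define a threshold by $\tau(q)_v=\log^+(1/r_v)$, plus $2$ at the infinite places. Its deep cells have density less than $1/q$. Since $\Omega(n^2/q^2)$ pairs lie in such a ball, $\|\tau(q)\|=O(q^2H)$.

\begin{corollary}\label{co:lower}
If $q\to\infty$ and $q\le n^{\gamma/24}$, then every threshold $\tau$ satisfies
\[ H=O\big(q^{20}W_\tau+w_{\tau(q)}(\pts)\big). \]
\end{corollary}
\begin{proof}
Let $R_v$ be the least radius for which every $L_i(\pts)$ has a fraction $1-1/q$ in some ball. We first show that
\begin{equation}\label{eq:range}
1+\int\log(R_v/r_v)\,dv=O(q^{20}W_\tau).
\end{equation}
Use Lemma \ref{le:det} with $\delta=q^{-6}$, and set $Y=Z_2(b')-Z_2(b)$ for independent $b,b'$. Applying the lemma first to $Z_3$ and then to $Z_1$ gives
\[ \Pr[Z_3(x)\in\ball]\le\Pr[Z_3(x)+Y\in e^{2\lambda_v}\ball]+2\delta. \]
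Start from a smallest ball that contains a fraction $1/q$ of $Z_3(\pts)$, say of radius $r$, and iterate $q^4$ times. Then a sum of $q^4$ independent copies of $Y$ lies in some ball of radius $\rho=e^{2q^4\lambda_v}r$ with probability at least $1/(2q)$.

Set $\theta_v=1/2$ for infinite $v$, $\theta_v=q^2$ for $\ell\le q^2$, and $\theta_v=1$ otherwise. We claim that $\Pr[|Y|_v>\theta_v\rho]\le1/q$. If not, then with probability $1-O(q^{-3})$ at least $q^3/2$ summands are this large. Condition on the summands up to sign. For infinite $v$, the Littlewood--Offord inequality \cite{Erdos45} bounds the probability of the ball by $O(q^{-3/2})$. For finite $v$, each large summand has order $j\ge q^2$ modulo the ball of radius $\rho$ about $0$. Fourier inversion and H\"older's inequality bound the probability by the maximum over such $j$ of $j^{-1}\sum_{l<j}|\cos(2\pi l/j)|^{q^3/2}=O(q^{-3/2})$. Both bounds are contradictions.

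So a ball of radius $\theta_ve^{2q^4\lambda_v}r$ contains a fraction $1-1/q$ of $Z_2(\pts)$. Exchanging $Z_2$ and $Z_3$ shows that $e^{2q^4\lambda_v}\ge2$ at every infinite place, so $1=O(q^{16}W_\tau)$. Since $\int\log^+\theta_v\,dv=O(q^3)$, using all choices of the forms gives \eqref{eq:range}.

Next, fix $L=L_i$ and a ball with center $z_v$ and radius $R_v$ that contains a fraction $1-1/q$ of $L(\pts)$. Set $\phi_v(x)=\log^+(|L(x)-z_v|_v/R_v)$. For $x\ne x'$, the quantity $\log|L(x-x')|_v$ differs from $\log R_v+\phi_v(x)+\phi_v(x')$ by at most
\[ \log^+(R_v/|L(x-x')|_v)+2\min\{\phi_v(x),\phi_v(x')\}, \]
plus $O(1)$ at the infinite places. Comparing with typical points shows that $\log^+r_v$, $\log^+(1/R_v)$, and $\EE\phi_v$ have integrals $O(H)$. Also, $\EE\min\{\phi_v(x),\phi_v(x')\}\le\EE\phi_v/q$, and
\[ \EE\int\log^+(r_v/|L(x-x')|_v)\,dv=O\big(H/q+w_{\tau(q)}(\pts)+1\big). \]
The terms $\log R_v$ and $\phi_v$ cancel in a cross-ratio. By \eqref{eq:range}, the cross-ratio of four random points of $L(\pts)$ has expected height $O(q^{20}W_\tau+w_{\tau(q)}(\pts)+H/q)$.

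Finally, consider six points that are not on a conic, and an infinitesimal motion that preserves all their cross-ratios under $Z_1,Z_2,Z_3$. The velocity of $Z_j(x)$ is then $f_j(Z_j(x))$, with $\deg f_j\le2$. The sum $\sum_jf_j(Z_j)$ vanishes at the six points, so it vanishes identically. The $Z_j^2$ are linearly independent, so the motion is a translation plus a dilation. Thus, the direction of $x_1-x_2$ is algebraic over the field of these cross-ratios. Outside a fixed hypersurface, its height is $O(1)$ times one plus the sum of their heights. Since $\pts$ is normalized, $H=O(q^{20}W_\tau+w_{\tau(q)}(\pts)+H/q)$, and we absorb the last term.
\end{proof}

The second determinant shows that two points are rarely close in both coordinates.

\begin{lemma}\label{le:close}
Let $4\le d\le n^{\gamma/2}$. For finite $v$ and $s>0$, let $\beta(v,s)$ be the fraction of pairs of distinct points that lie in a common ball of $\KK_v^2$ with radius $e^{-s}$ and density at most $d^{-2}$. Then $\iint\beta(v,s)\,ds\,dv=O(H/d)$.
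\end{lemma}
\begin{proof}
Choose $k=\binom{d+2}2$ independent points $x_j$, and evaluate the monomials of degree at most $d$ at them. This matrix is singular with probability $O(kn^{-3\gamma})$. Otherwise, at each finite place, subtract from every row the row of the nearest earlier point. The product formula gives
\[ \sum_j\int_{\rm finite}\ \max_{i<j,\ x_i\ne x_j}\log^+(1/|x_j-x_i|_v)\,dv=O(kdH). \]
The left side is always $O(k^2H)$, so the same bound holds for its expectation. Since $k\le d^2$, this expectation is $\Omega(k^2\iint\beta)$.
\end{proof}

\section{Descents}\label{sec:descent}

Let $C$ be a bad set of $m$ points, and let $\tau$ be a threshold. We abbreviate $\mu=\mu_C$, $K=K_\tau$, $N=N_\tau$, and $w=w_\tau(C)$.

\parag{Sampling a cell.}
To \emph{sample}, we choose a deep partition $\pi$ and a cell $B$ with probability proportional to mass. A uniform pair of distinct points of $B$ then has probability proportional to $K$. A statement holds \emph{with high probability} if it holds, with uniform error terms, on an event of probability $1-o(1)$.

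\begin{lemma}\label{le:sample}
Suppose that $\int_{\rm deep}|D_\pi|\,d\pi=o(wm)$, and that the deep joined pairs with $F(x-x')\notin D_\pi$ have mass $o(w)$. Then, with high probability, the sampled cell is bad with distance set $D_\pi$.
\end{lemma}
\begin{proof}
If $R\to\infty$ slowly, the cells with $|B|\le R|D_\pi|$ have mass $o(w)$. By Markov's inequality, with high probability almost all pairs of $B$ have their value in $D_\pi$. In particular, $D_\pi\neq\emptyset$ and $|B|\to\infty$.
\end{proof}

We call $\tau$ \emph{valid} for $C$ if three conditions hold. The hypotheses of Lemma \ref{le:sample} hold, possibly after shrinking $D$. We have $N=o(wm)$. Finally, $K$ is \emph{uniformly integrable}, meaning that every set of $o(m^2)$ pairs has deep mass $o(w)$.

\parag{Equidistribution.}
An \emph{observation} is a random variable $\omega$ whose law depends on a point $x$, such that $\Pr[\omega=\omega_0\mid x]$ takes a single nonzero value for each $\omega_0$. Its \emph{cost} is the sum of these values. When $x$ is uniform in $C$, its law given $\omega$ is uniform on a set $S\subset C$, and $\EE(1/|S|)\le\text{cost}/m$.

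One example is the part of a fixed partition that contains $x$. Its cost is the number of parts. The other example is the \emph{$A$-observation}, for a finite set $A$. It is $(a_1-x,\dots,a_{k_0}-x)$ when $x\in A$, where the $a_j$ are independent uniform points of $A$ and $k_0=10^{15}$. It is a fixed symbol when $x\notin A$. Its cost is at most $(|A-A|/|A|)^{k_0}+1$. This example is adapted from Katz and Koester \cite{KK} and from Croot and Sisask \cite{CS}.

A set $B\subset C$ is \emph{equidistributed} if the laws of $\omega$ for uniform $x\in B$ and for uniform $x\in C$ differ by $o(1)$ in total variation.

\begin{lemma}\label{le:equi}
For an observation of cost at most $T$,
\begin{equation}\label{eq:var}
\int_{\rm shallow}\sum_B\operatorname{Var}\mu_S(B)\,d\pi+\EE K(\mu_S,\mu_S)\le w+NT/m.
\end{equation}
Suppose that $NT=o(wm)$, and that with high probability the sampled cell has $T=o(|B|)$. Then all cells, deep or shallow, are equidistributed, except for cells of total mass $o(w)$.
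\end{lemma}
\begin{proof}
For \eqref{eq:var}, apply \eqref{eq:id} to $\mu_S-\mu$ and take expectations. For a deep cell $B$, set $b=\sqrt{|S\cap B|(|S\cap B|-1)}/|S|$. Then $K(\mu_S,\mu_S)=\int_{\rm deep}\sum_Bb^2$ and $0\le\mu_S(B)-b\le1/|S|$. Hence $\EE b\ge(1-T/|B|)\mu(B)$, and $\int_{\rm deep}\sum_B(\EE b)^2\ge(1-o(1))w$. By \eqref{eq:var}, the variances of $b$ over deep cells and of $\mu_S(B)$ over shallow cells have total $o(w)$. The total variation distance for $B$ is $\frac12\EE|\mu_S(B)/\mu(B)-1|$, so Markov's inequality completes the proof.
\end{proof}

\parag{Finding a valid threshold.}
Let $\delta\to0$ slowly. Repeatedly remove from $D$ a value with fewer than $m/\delta$ edges, or remove from $C$ a point with more than $\delta m$ non-neighbors. Only $o(m^2)$ non-edges ever appear, so only $o(m)$ points are removed. We call the resulting set \emph{clean}. A threshold is \emph{good} for a clean set if
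\begin{itemize}[noitemsep,topsep=2pt,leftmargin=5mm]
\item $N+H\le wm^{1/10}$,
\item the average of $\kappa_\tau(F(x-x'))$ over the edges is $O(w)$, and
\item the deep joined pairs with an exceptional endpoint have mass $o(w)$.
\end{itemize}

Set $\psi(x)=\EE_{x'\in C}K(x,x')$. Let $G$ be the Gram matrix of the signed measures $\delta_x-\mu$ under the positive semidefinite form \eqref{eq:id}. That is,
\[ G(x,x')=N(1_{x=x'}-1/m)+\psi(x)+\psi(x')-w-K(x,x'). \]
By the Schur product theorem, the entrywise cube of $G$ is positive semidefinite. Let $\alpha$ be a probability measure on points that have $\psi\le\Psi$. Off the diagonal, $G^3\le(2\Psi-K)^3\le O(\Psi^3)-K^3/2$ on its support. Therefore
\begin{equation}\label{eq:moment}
\EE_{\alpha\times\alpha}K^3=O\big(\Psi^3+N^3\|\alpha\|_2^2\big).
\end{equation}

\begin{lemma}\label{le:good}
A good threshold is valid, and satisfies $\EE|\psi-w|=o(w)$.
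\end{lemma}
\begin{proof}
Every value has at least $m/\delta$ edges, so $\int_{\rm deep}|D_\pi|=\sum_t\kappa_\tau(t)=o(wm)$.

Let $C_1$ be the set of points with $\psi\le2w$, which has at least $m/2$ points. For $j\ge2$, let $C_j$ be the set of points with $2^{j-1}w<\psi\le2^jw$. As $K=O(H)$, there are $O(\log m)$ classes, and the pairs that meet a class of fewer than $\sqrt m$ points have mass $o(w)$. For any other class, apply \eqref{eq:moment} to the average of the uniform measures on $C_j$ and on $C_{\le j}=C_1\cup\dots\cup C_j$. The mean of $K^3$ on $C_j\times C_{\le j}$ is $O(8^jw^3)$, and an $O(\delta)$ fraction of these pairs are non-edges. By H\"older's inequality, the non-edges have mass $O(\delta^{2/3}\sum_j2^jw\,\mu(C_j))+o(w)=o(w)$. So Lemma \ref{le:sample} applies.

Now apply Lemma \ref{le:equi} to the observation of whether $\psi(x)>w$. The sampled cell contains the same proportion of such points as $C$ does, up to $o(1)$. This means that $\EE(\psi-w)_+=o(w)$. Thus, all but $o(w)$ of the deep mass lies on $C_1\times C_1$. There the mean of $K^3$ is $O(w^3)$, which gives uniform integrability.
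\end{proof}

\begin{lemma}\label{le:basic}
Let $C$ be clean and spread, and let $0<\eps<1/2$. There are a good threshold and a number $m^{\eps\gamma/160}\le Q\le m^{\gamma/8}$ such that deep cells have density less than $1/Q$ and $w=\Omega(HQ^{-\eps})$.
\end{lemma}
\begin{proof}
Set $Q_0=m^{\gamma/8}$ and $q=Q_0^{\eps/20}$. Apply Corollary \ref{co:lower} to the threshold $Q_0\tau(Q_0)$, whose norm is $O(Q_0^3H)$. There are two cases.

If $w_{\tau(q)}(C)=\Omega(H)$, take $\tau=\tau(q)$ and $Q=q$. Then $\kappa_\tau=O(H)=O(w)$.

Otherwise, $w_{Q_0\tau(Q_0)}(C)=\Omega(HQ_0^{-\eps})$, and we take $Q=Q_0$. The $\Omega(\log Q)$ thresholds $(4p)^j\tau(Q)$ with $1\le(4p)^j\le Q$ have deep masses between $\Omega(HQ^{-\eps})$ and $O(H)$. So two consecutive masses have a bounded ratio. Let $\tau$ be the larger of these two thresholds. By \eqref{eq:kappa}, the average of $\kappa_\tau$ is $O(w)$.

In both cases $N+H=O(Q^3H)$, and the pairs with an exceptional endpoint have deep mass $O(H/Q)=o(w)$.
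\end{proof}

\parag{Descents have small difference sets.}
A \emph{descent} from $\pts$ is a random chain $\pts=C_0\supset C_1\supset\dots\supset C_J$ with $J=O(1)$. At step $j$, we may remove $o(|C_{j-1}|)$ points. We then sample a partition $\pi_j$ and a cell $C_j$, using a valid threshold that is determined by the earlier outcomes. Let $w_j$ be the deep mass in this step. Between steps, we may pass to a subsequence and condition on an event of probability $\Omega(1)$.

We always condition on statements that hold with high probability, and require error terms to be uniform over the outcomes. Results about bad sets then apply uniformly to all outcomes, as we see by applying them to the worst one. Similarly, we may assume that a given nonnegative random quantity is uniformly $o(1)$ or uniformly $\Omega(1)$.

Uniform integrability gives \emph{heredity}: a property of almost all pairs of one cell holds, with high probability, for almost all pairs of the later cells. In particular, every $C_j$ is normalized with the same $H$. By Lemma \ref{le:equi}, the last cell is equidistributed in $\pts$ for any fixed observation of bounded cost.

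Write $\bp=(\pi_1,\dots,\pi_J)$, $D_\bp=\bigcap_jD_{\pi_j}$, and $m=|C_J|$. Set $V=w_1H^{J-1}$, and define the \emph{loss} as $L=\prod_{j\ge2}\max\{1,H/w_j\}$. Let $(x,x')$ be a uniform pair of distinct points of $C_J$. The sampling probabilities telescope, so $(\bp,x,x')$ has probability density $O(L/(Vn^2))$ with respect to $d\bp$ and counting measure. Here $\bp$ ranges over the tuples in which $\pi_1$ is deep and every $\pi_j$ has $s>0$.

If $f\ge0$ and $\int f\,d\bp=O(Vn)$, then $\Pr[f(\bp)>RLm]=O(1/R)$. Indeed, for each $\bp$, the possible last cells with $Lm<f(\bp)/R$ are disjoint and contribute at most $nf(\bp)/R$ to $\sum Lm^2$. We apply this to two functions. For any $R\to\infty$, with high probability
\begin{equation}\label{eq:count}
|D_\bp|\le RLm,\qquad\text{and at most $RLmn$ pairs of $\pts$ are joined by all of $\pi_1,\dots,\pi_J$.}
\end{equation}

Let $\pts'\subset\pts$ minimize $|\pts'-\pts'|$ among the subsets with at least $0.9n$ points. Set $M=|\pts'-\pts'|/n$.

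\begin{lemma}\label{le:doubling}
For every descent and every $\eps>0$, with high probability $M\le(Lm^\eps)^{80}$.
\end{lemma}
\begin{proof}
By Lemmas \ref{le:spread}, \ref{le:good}, and \ref{le:basic}, we can extend the descent by boundedly many steps to reach a cell of size at most $m^{\eps/3}$, while multiplying the loss by at most $m^{\eps/2}$. It therefore suffices to prove the following: if a descent has $Lm\le Y$ with probability $\Omega(1)$, for a deterministic $Y$, then $M\le Y^{80}$. We condition on this event, and note that $Y\to\infty$.

Let $U_\bp$ be the set of vectors $a_1-x_1$ from rigid tuples whose twelve values are in $D_\bp$. With high probability, $|U_\bp|\le Y^{13}$ by \eqref{eq:count}, and $x-x'\in U_\bp$ by Lemma \ref{le:rigid}. Let $\lambda(u)$ be the measure of the tuples $\bp$ with $u\in U_\bp$ and $|U_\bp|\le Y^{13}$. These have $D_\bp\ne\emptyset$, so $\sum_u\lambda(u)=O(Y^{13}Vn)$. Hence $U=\{u:\lambda(u)\ge V/Y^2\}$ has size $O(Y^{15}n)$. By the density bound above, $x-x'\in U$ with high probability.

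Let $S,S'\subset\pts$ have size $\Omega(n)$. By equidistribution, $(x,x')\in S\times S'$ with probability $\Omega(1)$. By heredity, $\Omega(n^2)$ pairs of $S\times S'$ have their difference in $U$. In particular, there are $A_1,A_2\subset\pts$ of size $\Omega(n)$ with $|A_1-A_2|=O(Y^{45}n)$. Moreover, almost every $x\in\pts$ has $x-a\in U$ for at least $n/Y$ points $a$ of each of $A_1$ and $A_2$. The difference of two such points has at least $n^2/Y^2$ representations
\[ x-x'=(x-a_1)+(a_1-a_2)-(x'-a_2)\in U+(A_1-A_2)-U. \]
There are thus $O(Y^{77}n)$ such differences.
\end{proof}

\parag{Equidistributed cells are subgroups of finite index.}

\begin{lemma}\label{le:group}
Let $A\subset C$ have density at least $0.9-o(1)$. Let $B\subset C$ be equidistributed for the $A$-observation.
\begin{enumerate}[label=(\alph*),noitemsep,topsep=2pt]
\item If $B\subset b+\Lambda$ for a group $\Lambda$, then there is a group $\Gamma\supset\Lambda$ such that $[\Gamma:\Lambda]=O(|A-A|/|B|)$ and $b+\Gamma$ contains at least $0.8|C|$ points of $C$.
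\item If $B=C\cap(b+\Lambda)$ has density at least $0.8$, then it has density $1-o(1)$.
\item If $B$ is a cell at an infinite place, then it has density at least $0.8$.
\end{enumerate}
\end{lemma}
\begin{proof}
The observation reveals whether $x\in A$. So the density of $B\cap A$ in $B$ is that of $A$ in $C$, up to $o(1)$, and $B\cap A$ is equidistributed in $A$.

(a) Let $\nu$ be the law of $a-b$ modulo $\Lambda$, for uniform $a\in A$. Let $\lambda$ be a median of $\nu(g)$ for $g\sim\nu$. Set
\[ \phi=\min\{1,\nu/\lambda\},\qquad\phi_g=\phi(\cdot-g),\qquad\Phi(g)=\langle\nu,\phi_g\rangle. \]
Then $\lambda\|\phi\|_1\le1$ and $\Phi(0)\ge1/2$. If $x-b\equiv g$, then the average of $\phi(a_j-x)$ over $j$ has mean $\Phi(g)$ and variance at most $1/(4k_0)$. For $x\in B$ we have $g=0$. By equidistribution and Chebyshev's inequality, $\Sigma=\{g:|\Phi(g)-\Phi(0)|\le10^{-6}\}$ has $\nu(\Sigma)\ge0.99$.

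The function $\phi$ maximizes $\langle\nu,f\rangle-\frac\lambda2\|f\|_2^2$ over $0\le f\le1$. Comparing it with $\phi_g$ gives $\frac\lambda2\|\phi-\phi_g\|_2^2\le10^{-6}$ for $g\in\Sigma$. The set $\Sigma_0=\{g\in\Sigma:0<\nu(g)\le\lambda\}$ has $\nu(\Sigma_0)\ge1/3$. Hence $|\Sigma_0|\ge1/(3\lambda)$, and by Cauchy--Schwarz
\[ \frac19\le\sum_{g\in\Sigma_0}\nu(g)\Phi(g)\le\lambda\sum_h\nu(h)\sum_g\phi(g)\phi(h-g)\le\lambda\|\phi\|_2^2. \]
Set $X=\Sigma\cup(-\Sigma)$. By the triangle inequality, every $g$ in the $200$-fold sumset $200X$ has $\lambda\langle\phi,\phi_g\rangle\ge1/18$. Summing over $g$ gives $|200X|\le18/\lambda\le54|\Sigma_0|$.

If $200X$ were not the group generated by $X$, there would be elements of word length $0,3,\dots,198$. They would give $67$ disjoint translates of $X$ in $200X$, which is impossible. We take $\Gamma/\Lambda=200X$. The index bound holds because $A$ meets at most $|A-A|/|B\cap A|$ cosets of $\Lambda$.

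(b) Let $\beta\ge0.8-o(1)$ be the density of $B\cap A$ in $A$. The event $a_1-x\in\Lambda$ has probability $\beta$ for $x\in B\cap A$, and at most $\beta^2+(1-\beta)^2$ for $x\in A$. Hence $\beta=1-o(1)$.

(c) Let $f$ be a real linear functional of $L_i(x)\in\KK_v$. Suppose that a fraction $1/40$ of $A$ has $f$ larger than its maximum on $B$. Then $\Pr_a[f(a-x)>0]$ is at least $1/40$ for $x\in B$, but at most $1/80$ for the top fraction $1/80$ of $A$. The observation estimates this probability, contradicting equidistribution. Applying this to the four sides of the square shows that $B$ contains $90\%$ of $A$.
\end{proof}

Consider an equidistributed cell $B$ of $\pi=(v,i,s)$ with density less than $0.8$. Then $v$ is finite and $[\Gamma:\Lambda_\pi]=\ell^f$ for some $f\ge1$. Since $\ell^f\Gamma\subset\Lambda_\pi$, we obtain
\begin{equation}\label{eq:index}
|B|=O(|A-A|/\ell^f),\quad\text{and $(v,i,s-f\log\ell)$ has a cell of density at least $0.8$.}
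\end{equation}

\section{The linear bound}\label{sec:proof}

\parag{The partitions of a bad set.}
Let $\pts$ be bad, spread, and clean. Take a threshold and a number $Q$ from Lemma \ref{le:basic}, and let $w^*$ be the deep mass. A descent of one step has no loss, so Lemma \ref{le:doubling} gives $M=|B|^{o(1)}$ for the sampled cell. By Lemma \ref{le:equi}, all cells are equidistributed for the $\pts'$-observation, except for \emph{irregular} cells of total mass $o(w^*)$.

Let $\sigma_v\ge0$ be the supremum of the $s\geq 0$ for which some $(v,i,s)$ has a cell of density at least $0.8$, or zero if there is none. Then $\int\sigma_v\,dv=O(H)$. By \eqref{eq:index}, a regular cell with $s>\sigma_v$ lies at a finite place and has density
\begin{equation}\label{eq:regular}
O\big(M/\max\{\ell,e^{s-\sigma_v}\}\big).
\end{equation}

\begin{lemma}\label{le:H}
Every normalized bad set has $H=n^{o(1)}$. Moreover, $w^*\to\infty$, and so $H\to\infty$.
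\end{lemma}
\begin{proof}
The cells in \eqref{eq:regular} have $\ell=O(Mn)$, so their total mass is $O(M\log^2n)$. The deep cells with $s\le\sigma_v$ have mass $O(H/Q)=o(w^*)$. Thus $w^*\le n^{o(1)}$ and $H\le n^{\eps+o(1)}$, where $\eps$ is arbitrary.

At an infinite place, let $r$ be the least radius of a disc that contains half of $L_1(\pts)$. When $r/3\le e^{-s}\le r/2$, the largest cell of $(v,1,s)$ has density between $\Omega(1)$ and $1/2$. It is irregular by Lemma \ref{le:group}(c), so $1=o(w^*)$.
\end{proof}

Fix $\eps=1/4$ in Lemma \ref{le:basic}, and set $y_0=(MH)^2=n^{o(1)}$ and $y_1=\sqrt Q\le n^{\gamma/16}$. For $y_0\le y\le y_1$, define the threshold $\rho(y)$ to be $\sigma_v+2\log y$ when $\ell\le y$, to be $\sigma_v$ when $\ell>y$, and to be $\sigma_v+2$ at the infinite places. We take $y$ to be an integer and ignore rounding. We write $K_y$, $\psi_y$, and $w_y(C)$ for the quantities of the threshold $4p\rho(y)$. By Chebyshev's bound on primes, this threshold has norm $O(y)$. Note that $K_y$ increases as $y$ decreases. From now on,
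\[ w_y=w_y(\pts)\qquad\text{and}\qquad w=w_{y_1}. \]
The deep cells of Lemma \ref{le:basic} that are shallow for $y_1$ have mass $O(y_1/Q)$. So $w\ge w^*-o(1)$.

A partition is \emph{main} for $y$ if $\ell>y$ and $s>4p\sigma_v$. Call a joined pair \emph{negligible} if, for some $y\in[y_0,y_1]$, one of the following holds:
\begin{itemize}[noitemsep,topsep=2pt,leftmargin=5mm]
\item its partition is deep for $\rho(y)$ but is not main;
\item its partition is main and it has an exceptional endpoint;
\item its partition is main for $y_1$ and $|x-x'|_v\le e^{-s/2}$.
\end{itemize}
The negligible pairs have mass $o(w)$. Indeed, irregular cells contribute $o(w)$. By \eqref{eq:regular}, the regular cells contribute
\[ O\Big(HM/y_0+\sum_\ell M/\max\{\ell,y_0\}^2\Big)=o(1) \]
to the first two kinds. A pair of the third kind lies in a ball that is contained in a cell of $(v,i,s/2)$. If that cell is regular, then the ball has density $O(M/y_1)$, and Lemma \ref{le:close} with $d=y_1^{1/4}$ bounds the mass by $o(1)$.

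Together with \eqref{eq:kappa}, this shows that every threshold $4p\rho(y)$ is good for $\pts$.

\begin{lemma}\label{le:conc}
After removing $o(n)$ points, the following hold for all $y\in[y_0,y_1]$ simultaneously.
\begin{enumerate}[label=(\alph*),noitemsep,topsep=2pt]
\item If $C\subset\pts$ and $|C|\ge y$, then $w_y(C)\le(1+o(1))w_y$. If $|C|\ge y^3$, then the mean of $K_y^3$ on $C^2$ is $O(w_y^3)$.
\item If $R\to\infty$, then almost every pair has $K_y=(1+o(1))w_y$ for all $y$ with $w_y\ge Rw$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{le:good}, $\EE|\psi_y-w_y|=o(w_y)$ uniformly in $y$, and removing $o(n)$ points changes $w_y$ by a factor of $1+o(1)$. Remove the points with $\psi_{y_1}>2w$. By \eqref{eq:moment}, both $K_{y_1}$ and its Gram matrix $G$ now have norm $O(w)$ in $L^2(\mu_\pts\times\mu_\pts)$.

Let $E(x,x')$ be the measure of the partitions that are deep for $y$, shallow for $y_1$, and have $x,x'$ in one cell. Then $E$ is positive semidefinite, and $K_y=K_{y_1}+E$ off the diagonal. Let $\tilde E$ be obtained from $E$ by centering its rows and columns. We have $0\preceq\tilde E\preceq G$, so $\|\tilde E\|_2=O(w)$. If $f$ is the centered row mean of $E$, then
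\[ \|f\|_2^4=\langle f,E1\rangle^2\le\langle f,Ef\rangle\langle1,E1\rangle=O(w\|f\|_2^2\,w_y). \]
Thus $K_y$, and also $\psi_y$, has variance $O(ww_y)$.

Fix $\eta>0$, and group the values of $y$ by the integer part of $\log_{1+\eta}(w_y/w)$. Apply Chebyshev's inequality to the two extreme members of each group, and use monotonicity. Outside an $O_\eta(1/R)$ fraction of the pairs, $K_y=(1+O(\eta))w_y$ whenever $w_y\ge Rw$. This proves (b).

The same argument applies to $\psi_y$. For fixed $\eta$ and $R$, the boundedly many remaining groups are covered by the first sentence of the proof. So we may keep only points that have $\psi_y\le(1+o(1))w_y$ for all $y$. Part (a) follows from \eqref{eq:moment} and from \eqref{eq:id} with $\alpha=\mu_C-\mu_\pts$, both applied before this last removal.
\end{proof}

We keep writing $\pts$ and $\pts'$ for the points that remain. We can now prove the main result, which we first restate.

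\vspace{2mm}
\noindent{\bf Theorem \ref{th:robust}.}
\emph{For every even $p\ge4$ there exists $c>0$ with the following property. Let $\pts$ be a set of $n\ge2$ points in $\RR^2$, and let $D$ be a set of at most $cn$ positive numbers. Then at least $cn^2$ ordered pairs of distinct points of $\pts$ span an $\ell_p$ distance that is not in $D$.}

\begin{proof}
Assume for contradiction that there is a bad set $\pts$, and prepare it as above. We build a descent that samples only main partitions and has deep mass $\Omega(w)$ at every step. Its length will be less than a constant $J$ that depends only on $p$ and on an upper bound for $\log n/\log y_1$. Set $T=(M^3H^J)^{2k_0}$.

Let $C$ be the last cell of such a descent, and let $m=|C|$. The loss is at most $H^{J-1}$. Applying Lemma \ref{le:H} to $C$ and then Lemma \ref{le:doubling} gives
\begin{equation}\label{eq:T}
T=m^{o(1)}.
\end{equation}
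Set $\Lambda_\bp=\bigcap_j\Lambda_{\pi_j}$. By \eqref{eq:count} and Cauchy--Schwarz,
\begin{equation}\label{eq:cosets}
\text{any $\Omega(n)$ points of $\pts$ meet $\Omega(n/(H^Jm))$ cosets of $\Lambda_\bp$.}
\end{equation}
The set $A=C\cap\pts'$ has density at least $0.9-o(1)$ in $C$. The translates of $A-A$ by points of $\pts'$ from distinct cosets are disjoint subsets of $\pts'+\pts'-\pts'$. Hence $|A-A|=O(M^3H^Jm)$. In particular, the $A$-observation and the $\pts'$-observation both have cost at most $T$.

\parag{States.}
Set $\bar y(C)=\min\{y_1,m^{\gamma/2}\}$. A \emph{state} consists of such a descent and a number $y$ with
\[ \bar y(C)\le y\le\min\{y_1,m/T\}\qquad\text{and}\qquad w_y(C)=\Omega(w). \]
We also require a state to be either \emph{low}, meaning that $w_{\bar y(C)}=O(w)$, or \emph{high}, meaning that $w_y/w\to\infty$. If only this last requirement fails, then replacing $y$ by $\bar y(C)$ gives a high state, by heredity and Lemma \ref{le:conc}(b).

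In a state, $w_y(C)=\Theta(w_y)$ and $K_y$ is uniformly integrable on $C$. For a low state, this follows from $K_y\le K_{\bar y(C)}$ and the third moment in Lemma \ref{le:conc}(a). For a high state, almost all pairs of $C$ have $K_y=(1+o(1))w_y$, while the mean is at most $(1+o(1))w_y$. By heredity, the negligible pairs therefore have deep mass $o(w_y)$ in $C$.

Remove from the distance set of $C$ the values with $\kappa_{4p\rho(y)}>Rw_y$, where $R\to\infty$ slowly. By \eqref{eq:kappa} and heredity, this destroys $o(m^2)$ edges. So $4p\rho(y)$ is valid for $C$, and we can take another step.

The sampled cell $B$ satisfies \eqref{eq:T}, and $NT=O(yT)=o(wm)$. By Lemma \ref{le:equi}, with high probability $B$ is equidistributed in $C$ for both observations. By induction, every cell of the descent is equidistributed in $\pts$ for the $\pts'$-observation. By \eqref{eq:index} and Lemma \ref{le:group}(b), with high probability either $B$ has density $1-o(1)$ in $C$, or
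\begin{equation}\label{eq:shrink}
|B|\le Tm/y.
\end{equation}
In the first case we say that $B$ and its partition are \emph{frozen}. The frozen partitions contribute the same amount to $K_y$ on almost all pairs of $C$, up to $o(w_y)$. A state is \emph{frozen} if frozen cells carry all but $o(w_y)$ of its deep mass.

\parag{An upper bound for frozen states.}
We claim that every frozen state satisfies
\begin{equation}\label{eq:upper}
w_y(C)\le w_{y_1}(C)+11w+o(w_y).
\end{equation}
We may assume that $y<y_1$. Let $\mathcal F$ be the set of frozen partitions that are main for $y$ and shallow for $y_1$. These have $y<\ell\le y_1$, and it suffices to show that $\mathcal F$ has measure at most $11w$.

Let $\bp'$ consist of the sampled partitions with $\ell\le y_1$. Let $\bp''$ be the initial part of $\bp$, up to the first cell of size at most $n^{1/8}$. A state with $y<y_1$ has $m<y_1^{2/\gamma}\le n^{1/8}$. So this cell exists, and all partitions of $\bp''$ have $\ell>y_1$.

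Fix $\pi\in\mathcal F$. Its frozen cell is almost all of $C$, so it is equidistributed in $\pts$. Apply Lemma \ref{le:group}(a) in $\pts$, with $\Lambda=\Lambda_\bp\cap\Lambda_\pi$. We obtain a group $\Gamma$ with $[\Gamma:\Lambda]=O(Mn/m)$, and a coset $b+\Gamma$ that contains at least $0.8n$ points of $\pts$. By \eqref{eq:cosets},
\[ [\Gamma\cap\Lambda_\bp:\Lambda]=O(MH^J)<y<\ell. \]
This index is a power of $\ell$, so it equals one. The order of $(\Gamma\cap\Lambda_{\bp'})/(\Gamma\cap\Lambda_\bp)$ involves only primes larger than $y_1$. We conclude that $\Gamma\cap\Lambda_{\bp'}\subset\Lambda_\pi$.

The indices of $\Gamma\cap\Lambda_{\bp'}$ and $\Gamma\cap\Lambda_{\bp''}$ in $\Gamma$ are coprime, so their product is $O(Mn/m)$. By \eqref{eq:cosets} for $\bp''$, the first index is at most $n^{1/4}$.

Now split $\pts$ by the cosets of $\Lambda_{\bp'}$, and merge all parts with fewer than $\sqrt n$ points into one. This gives an observation of cost at most $\sqrt n+1$ that does not depend on $\pi$. The merged part contains at most $n^{3/4}$ points of $b+\Gamma$. For every other part $S$, the set $S\cap(b+\Gamma)$ lies in a single cell of $\pi$. Summing over the cells of $\pi$ in $\pts$, we get
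\[ \EE\sum_B\mu_S(B)^2\ge0.64-o(1). \]
By \eqref{eq:regular}, a cell of $\pi$ with density at least $1/2$ in $\pts$ is irregular. So, outside a set of partitions of measure $o(w)$, we have $\sum_B\mu_\pts(B)^2\le1/2$ and $\sum_B\operatorname{Var}\mu_S(B)\ge0.1$. Applying \eqref{eq:var} to $\pts$ and the threshold of $y_1$ proves \eqref{eq:upper}.

It follows that no frozen state is high. In a high state, heredity and uniform integrability give $w_{y_1}(C)=o(w_y)$, which contradicts \eqref{eq:upper}.

\parag{Reaching a frozen state.}
Let $\eta>0$. We claim that every state $(C,y)$ is low, and extends to a frozen state $(C',y')$ with $y'\le y$ and
\begin{equation}\label{eq:freeze}
w_y(C')\ge(1-\eta)w_y(C).
\end{equation}
If the state is not frozen, sample a cell $B$ and condition on it not being frozen. By \eqref{eq:shrink}, $|B|\le m/\sqrt y$. A uniform pair of $B$ is weighted by the non-frozen part of $K_y$, while the frozen part is essentially constant. Weighting a variable by its size can only increase it stochastically. Let $\eta'>0$. By uniform integrability, for a large constant $R$ the expectation of $\min\{K_y,Rw_y\}$ on this pair is at least $(1-\eta'/2)w_y(C)$. So $w_y(B)\ge(1-\eta')w_y(C)$ with probability $\Omega(1)$. We condition on this event and replace $C$ by $B$.

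We keep $y$ if $y\le|B|/T$. Otherwise, we lower it to $|B|/T$. A state of the latter kind is frozen: by \eqref{eq:shrink} its non-frozen cells would have at most $T^2$ points, which contradicts \eqref{eq:T} for those cells. If at some point the result is neither low nor high, we lower $y$ to $\bar y$. This happens at most once, since the states that follow a high state are high.

Each value of $y$ is used for at most $4/\gamma+2\log n/\log y_1$ steps, so we reach a frozen state. As it is not high, no state along the way was high. A small enough $\eta'$ gives \eqref{eq:freeze}.

Apply this to the state $(\pts,y_1)$ with $\eta=1/2$. We obtain a frozen state whose cell $C^*$ has $\Delta=w_{y_1}(C^*)\ge w/2$ and $\Delta=O(w)$. Since the state is frozen and low, $K_{y_1}=\Delta+o(w)$ on almost all pairs of $C^*$. By heredity and uniform integrability, every later state has $w_{y_1}(C)=\Delta+o(w)$. By \eqref{eq:upper}, every later frozen state satisfies
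\begin{equation}\label{eq:cap}
\Delta-o(w)\le w_y(C)\le\Delta+12w.
\end{equation}

\parag{A frozen state has new primes.}
Let $(C,y)$ be a frozen state with $C\subset C^*$, and write $\bar y=\bar y(C)$. We claim that, for a constant $c_1>0$ that depends only on $p$,
\begin{equation}\label{eq:grow}
w_{\bar y}(C)\ge w_y(C)+c_1w.
\end{equation}
Let $\sigma'_v$ be defined like $\sigma_v$, but for $C$, and set $\tau=\max\{4p\rho(\bar y),\sigma'\}$. Then $\|\tau\|=O(m^{\gamma/2})$, and every frozen partition is shallow for $\tau$. Remove $o(m)$ points to make $C$ spread. For this set,
\[ W_\tau\le w_{\bar y}(C)-w_y(C)+o(w). \]
Apply Lemma \ref{le:det} to it with $\delta=1/20$, obtaining numbers $\lambda_v$ with $\int\lambda_v\,dv=O(W_\tau)$.

Let $\pi=(v,i,s)$ be frozen and main for $y_1$, and suppose that $s\ge2\lambda_v$. Choose $Z_3$ to be a multiple of $L_i$. Since $\ell$ is large, the fixed coefficients that relate the forms are units at $v$. By Lemma \ref{le:det}, $Z_1(a)+Z_2(b)$ lies in a ball of radius $e^{-s/2}$ with probability at least $0.9$. As $a$ and $b$ are independent, each of $Z_1(C)$ and $Z_2(C)$ has $90\%$ of its points in a ball of this radius. So more than half of the pairs of $C$ are joined by $\pi$ and satisfy $|x-x'|_v\le e^{-s/2}$. These pairs are negligible, so such partitions have measure $o(w)$.

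The frozen partitions that are main for $y_1$ have measure $\Delta+o(w)$. Hence
\[ w/2\le\Delta\le2p\int\lambda_v\,dv+o(w), \]
which proves \eqref{eq:grow}.

\parag{Completing the proof.}
Given a frozen state $(C,y)$ as above, pass to the state $(C,\bar y(C))$, and extend it to a new frozen state. By \eqref{eq:grow}, \eqref{eq:freeze} with a small $\eta$, and \eqref{eq:cap}, this round increases the deep mass by at least $c_1w/2$. After $\lceil25/c_1\rceil$ rounds we contradict \eqref{eq:cap}. The number of rounds and the number of steps in each round are bounded independently of $T$, so $J$ can indeed be fixed in advance. Thus, there is no bad set.
\end{proof}

\end{document}
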